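\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\B{\mathcal B}
\newcommand\W{\mathcal W}
\newcommand\one{\mathbf 1}
\newcommand\ii{\mathrm i}
\newcommand\ep{\varepsilon}
\newcommand\Var{\operatorname{Var}}
\renewcommand\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp limit theorems for the real roots]{Random polynomials: a zero-free disc and sharp limit theorems for the real roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of real roots of a random polynomial with independent coefficients of polynomial growth is asymptotically normal, by work of Maslova, of O.~Nguyen and Vu, and of N.~Nguyen.

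We prove that its moment generating function has no zeros in a disc that does not depend on the degree $n$. We obtain the optimal rate $(\log n)^{-1/2}$ in the central limit theorem, both in Kolmogorov distance and, against a discrete Gaussian law, in total variation. We also obtain asymptotic formulas for the point and tail probabilities up to distance $c\log n$ from the mean. The coefficients may be discrete and need not be identically distributed. The usual $(2+\ep)$-moment hypothesis is replaced by one that allows infinite variance.
\end{abstract}

\maketitle

\section{Introduction}

Let $\xi_0,\dots,\xi_n$ be independent real random variables and let $c_0,\dots,c_n$ be real weights. Both may depend on $n$. Put
$$P_n(x)=\sum_{i=0}^n c_i\xi_ix^i .$$
Let $N_n$ be the number of real roots of $P_n$, counted with multiplicity, with $N_n=0$ if $P_n\equiv0$. Write $\mu_n=\E N_n$ and $\sigma_n^2=\Var N_n$.

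The mean $\mu_n$ has been understood for a long time. See \cite{Kac,IM} for the Kac polynomial, where all $c_i=1$, and \cite{DOV} for weights of polynomial growth. Maslova \cite{Mas1,Mas2} found the variance for the Kac polynomial and proved a central limit theorem (CLT). O.~Nguyen and Vu \cite{NV} extended the CLT to weights of polynomial growth, assuming that $\sigma_n^2\gg\log n$. They verified this assumption for an important subclass, and Do and N.~Nguyen \cite{DN} did so for weights with power asymptotics. N.~Nguyen \cite{N} recently removed it. The outcome is the following theorem.

\begin{theorem}[\cite{NV,N}]\label{thm:old}
Suppose that the $\xi_i$ have mean zero, variance one and uniformly bounded $(2+\ep)$-moments, and that $|c_i|\asymp(1+i)^\rho$ with $\rho>-1/2$. Then $\sigma_n^2\asymp\log n$, and $(N_n-\mu_n)/\sigma_n$ converges in distribution to the standard normal law.
\end{theorem}

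The proof compares $P_n$ with a Gaussian polynomial near $\pm1$, and bounds the number of remaining roots by $O(\log^{2/5}n)$ in $L^2$. This is too coarse to reach the natural error $1/\sigma_n$, or the probability of a single value of $N_n$. We determine the law of $N_n$ to that precision, for a larger class of polynomials.

Fix $p\in(1,2]$, exponents $\rho,\rho'>-1/p$, a constant $K\ge1$, and a positive function $V$ that is regularly varying at infinity with index $2-p$. Call an index $i$ \emph{regular} if $K\le i\le n-K$. Our hypotheses are as follows.
\begin{itemize}
\item[(B1)] $\E|\xi_i|\le K$ for all $i$. For regular $i$ and all $\lambda\ge K$,
$$K^{-1}V(\lambda)\le \E\,\xi_i^2\one_{|\xi_i|\le\lambda}\le KV(\lambda).$$
\item[(B2)] $\E\xi_i=0$ for regular $i$.
\item[(B3)] With $v_i=(1+i)^\rho\big(1-\frac{i}{n+1}\big)^{\rho'}$, we have $|c_i|\le Kv_i$ for all $i$, and $|c_i|\ge v_i/K$ for regular $i$.
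\end{itemize}
These cover the following cases.
\begin{itemize}
\item Conditions (A1)--(A3) of \cite{NV}, with (A3) imposed also at $i=n$. Take $p=2$, $V=1$ and $\rho'=0$.
\item Centered $\xi_i$ with $\E\xi_i^2\ll1$ and $\E|\xi_i|\gg1$, again with $V=1$. No Lindeberg condition is needed.
\item Centered iid $\xi_i$ in the domain of attraction of the normal law, or of a stable law of index $p>1$. Take $V$ to be the truncated second moment \cite[XVII.5]{Fe}.
\end{itemize}

Let $\Phi$ and $\varphi$ be the standard normal distribution function and density. Since $N_n$ has the parity of $\deg P_n$, a local statement must involve
$$\pi_n(k)=\P(N_n\equiv k \bmod 2).$$
If $c_n\xi_n\neq0$ almost surely, this is $1$ for $k\equiv n$ and $0$ otherwise. Our first result is the optimal form of the CLT.

\begin{theorem}\label{thm:main}
Assume \textup{(B1)--(B3)}. For large $n$ we have $\sigma_n^2\asymp\log n$,
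\begin{equation}\label{eq:BE}
\sup_{x\in\R}\left|\P\Big(\frac{N_n-\mu_n}{\sigma_n}\le x\Big)-\Phi(x)\right|\asymp\frac1{\sqrt{\log n}},
\end{equation}
and
\begin{equation}\label{eq:TV}
\sum_{k\in\Z}\left|\P(N_n=k)-\frac{2\pi_n(k)}{\sigma_n}\,\varphi\Big(\frac{k-\mu_n}{\sigma_n}\Big)\right|\ll\frac1{\sqrt{\log n}} .
\end{equation}
\end{theorem}

Behind it lies a theorem of Lee--Yang type.

\begin{theorem}\label{thm:LY}
Assume \textup{(B1)--(B3)}. There is a constant $z_0>0$ such that, for large $n$, the function $\E e^{zN_n}$ has no zeros in the complex disc $|z|\le z_0$. On this disc, the branch $\Psi_n(z)=\log\E e^{zN_n}$ with $\Psi_n(0)=0$ satisfies $|\Psi_n(z)|\ll\log n$, and
$$\big|\E(-1)^{N_n}e^{zN_n}\big|\le5\,\big|\E e^{zN_n}\big|.$$
\end{theorem}

We also get exact asymptotics far into the tails. For real $h$, let $\P_h$ be the probability measure with density $e^{hN_n}/\E e^{hN_n}$.

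\begin{theorem}\label{thm:LD}
Assume \textup{(B1)--(B3)}. There is $c>0$ such that the following holds for large $n$, uniformly over real $y=\mu_n+x\sigma_n$ with $|y-\mu_n|\le c\log n$. The equation $\Psi_n'(h)=y$ has a unique solution $h\in(-z_0,z_0)$, and
$$\Psi_n^*(y):=hy-\Psi_n(h)=x^2/2+O(|x|^3/\sigma_n).$$
If $y$ is an integer, then
\begin{equation}\label{eq:local}
\P(N_n=y)=\frac{e^{-\Psi_n^*(y)}}{\sqrt{2\pi\Psi_n''(h)}}\left(2\,\P_h(N_n\equiv y\bmod2)+O\Big(\frac1{\log n}\Big)\right).
\end{equation}
If $x\ge0$, then
\begin{equation}\label{eq:cramer}
\frac{\P(N_n\ge y)}{1-\Phi(x)}=e^{x^2/2-\Psi_n^*(y)}\left(1+O\Big(\frac{1+|x|}{\sqrt{\log n}}\Big)\right).
\end{equation}
For $x\le0$, the same formula holds for $\P(N_n\le y)/\Phi(x)$.
\end{theorem}

\begin{corollary}
These theorems hold for Kac polynomials, hyperbolic polynomials and their derivatives, whenever the $\xi_i$ are iid with mean zero and finite positive variance.
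\end{corollary}

\begin{remark}
The range in Theorem \ref{thm:LD} has the largest possible order, since $N_n\ge0$ and $\mu_n\ll\log n$. The radius $z_0$ cannot be arbitrary. Indeed, for a Kac polynomial with $\P(\xi_i=0)=q\in(0,1)$, the root at the origin gives $\E e^{hN_n}\ge(1-q)(qe^h)^n$.
\end{remark}

\begin{remark}
We do not treat $p\le1$, exponents $\rho\le-1/p$, or non-centered coefficients. For the last of these, see \cite{DNO,N}.
\end{remark}

{\bf Related literature.}
Can and O.~Nguyen \cite{CN} conjectured that $\P(|N_n-\mu_n|\ge\ep\log n)\ll n^{-c(\ep)}$ for Kac polynomials, and proved this for the lower tail. The Gaussian case is settled in \cite{Hyp}. The bound follows under (B1)--(B3) from Theorem \ref{thm:LY} and Markov's inequality. A Berry--Esseen bound with a logarithmic loss for Gaussian Weyl polynomials appears in \cite{WLL}.

Several of our tools have precedents. Matching the scale of a root with a block of coefficients goes back to Maslova, and we count roots by Jensen's inequality as in \cite{NV}. The passage from zero-free regions to limit theorems is well established \cite{LPRS,MS,FMN,SS}. The alternating sums of Section \ref{sec:LY} are of the same kind as Boolean cumulants \cite{SW} and the centered moments of \cite{SS}. Extracting a Bernoulli component to prove a local theorem is a device of McDonald \cite{McD}. Anti-concentration from lacunary terms is used in \cite{NNV}. Michelen and Yakir \cite{MY} exclude double zeros inside the unit disc by a perturbation argument, and Section \ref{sec:low} proves a quantitative statement of that kind for real zeros.

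{\bf Notations.}
The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise, they and the constants implied by $O,\ll,\asymp$ depend only on $p,\rho,\rho',K,V$. We always take $n$ large. Intervals of indices are sets of integers, and $\ii=\sqrt{-1}$.

\section{The Cutting Method}\label{sec:method}

We make no comparison with Gaussian coefficients. Instead we cut $P_n$ into pieces, and show that the number of real roots is almost additive over the pieces.

Let $T=\lfloor\log_2n\rfloor-2$, and call $0,1,\dots,2T$ \emph{sites}. Partition $\{0,\dots,n\}$ into the \emph{blocks}
$$\B_0=\{0,1\},\qquad \B_k=[2^k,2^{k+1})\quad(1\le k<T),\qquad \B_T=[2^T,n-2^T],$$
and $\B_{2T-k}=n-\B_k$. Partition $\R$ into
$$\W_0=(\tfrac12,\infty),\qquad \W_t=(2^{-t-1},2^{-t}]\quad(1\le t<T),\qquad \W_T=[-2^{-T},2^{-T}],$$
and $\W_{2T-t}=-\W_t$. We say that $x=\pm e^{-w}$ lies in \emph{window} $t$ if $w\in\W_t$. We put $x=0$ in window $0$.

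For an interval $J$ of sites, set
$$X_k(x)=\sum_{i\in\B_k}c_i\xi_ix^i,\qquad P_J=\sum_{k\in J}X_k .$$
Let $Y_t(J)$ be the number of roots of $P_J$ in window $t$. We set $Y_t(J)=0$ if $t\notin J$ or $P_J\equiv0$. Put $N(J)=\sum_tY_t(J)$. Thus $N(J)$ depends only on the blocks in $J$, and $N([0,2T])=N_n$. Define
$$U([a,b])=N([a,b])-N([a+1,b])-N([a,b-1])+N([a+1,b-1]),$$
where $N(\emptyset)=0$. Summing over the nonempty subintervals of $J$ gives
\begin{equation}\label{eq:mobius}
N(J)=\sum_{I\subset J}U(I).
\end{equation}

Conditions (B1)--(B3) are preserved by $x\mapsto-x$. Up to a constant factor in the weights, they are also preserved by the reversal $P_n(x)\mapsto x^nP_n(1/x)$, which exchanges $\rho$ with $\rho'$ and site $k$ with site $2T-k$.

We need three facts about $N(J)$, each under (B1)--(B3). The first says that long intervals rarely contribute to \eqref{eq:mobius}.

\begin{proposition}\label{prop:loc}
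For every interval $J$ of sites, $\P(U(J)\ne0)\ll e^{-c|J|}$.
\end{proposition}

\begin{proposition}\label{prop:exp}
For every interval $J$ of sites, $\E e^{cN(J)}\le C^{|J|}$.
\end{proposition}

The third fact says that a local change can create exactly two roots.

\begin{proposition}\label{prop:switch}
There are $\delta>0$ and $B_0$ such that for every $B$ there is $k_0$ with the following property. Let $k\ge k_0$, and let $J\subset[1,T-1]$ be an interval with
$$[k-B_0,k+B_0]\subset J\subset[k-B,k+B].$$
Let $N'(J)$ be the value of $N(J)$ after the blocks $k$ and $k+1$ are replaced by independent copies. Then $\P(N'(J)-N(J)=2)\ge\delta$.
\end{proposition}

Propositions \ref{prop:loc} and \ref{prop:exp} will give Theorem \ref{thm:LY}. Propositions \ref{prop:loc} and \ref{prop:switch} will give the following decomposition.

\begin{proposition}\label{prop:bin}
On a suitable probability space there are a $\sigma$-field $\mathcal F$ and $\mathcal F$-measurable integers $N',M$ with the following properties. Given $\mathcal F$, the law of $N_n$ is that of $N'+2\,\mathrm{Bin}(M,\frac12)$. Moreover, $\P(M<c\log n)\le n^{-c}$.
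\end{proposition}

We now deduce the limit theorems from Theorem \ref{thm:LY} and Proposition \ref{prop:bin}.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:LD}]
We drop the subscript $n$. By Cauchy's estimates, the first four derivatives of $\Psi$ are $O(\log n)$ on $|z|\le z_0/2$. Also $\Psi''(0)=\sigma^2\ge\E M\gg\log n$. So for a small constant $h_0$ and all real $|h|\le h_0$,
$$\sigma_h^2:=\Psi''(h)\asymp\log n .$$
Let $y=\Psi'(h)$ and $\chi(\theta)=\E_he^{\ii\theta(N-y)}$. For a small constant $\theta_0$ and $|\theta|\le\theta_0$,
\begin{equation}\label{eq:taylor}
\chi(\theta)=\exp\Big(-\tfrac12\sigma_h^2\theta^2-\tfrac{\ii}6\Psi'''(h)\theta^3+O(\theta^4\log n)\Big),
\end{equation}
and the last two terms in the exponent total at most $\sigma_h^2\theta^2/4$ in modulus.

With $s=\sigma_h\theta$, this gives $|\chi(\theta)-e^{-s^2/2}|\ll\sigma^{-1}|s|^3e^{-s^2/4}$. Esseen's smoothing inequality \cite[XVI.3]{Fe} yields
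\begin{equation}\label{eq:tiltBE}
\sup_u|\P_h(N-y\le u\sigma_h)-\Phi(u)|\ll1/\sigma .
\end{equation}
The case $h=0$ is the upper bound in \eqref{eq:BE}. The lower bound holds because, by Chebyshev's inequality, $N$ has an atom of mass $\gg1/\sigma$.

The function $\Psi'$ is increasing on $(-z_0,z_0)$, and $\Psi'([-h_0,h_0])$ contains every $y=\mu+x\sigma$ with $|y-\mu|\le c\log n$. Taylor's formula gives
\begin{equation}\label{eq:saddle}
h=\frac x\sigma\big(1+O(|x|/\sigma)\big),\qquad \sigma_h=\sigma\big(1+O(|x|/\sigma)\big),\qquad \Psi^*(y)=\frac{x^2}2+O(|x|^3/\sigma).
\end{equation}

For $u\ge0$ let
$$m(u)=\int_0^\infty e^{-uv}\varphi(v)\,dv=e^{u^2/2}(1-\Phi(u)).$$
Then $m(u)\asymp(1+u)^{-1}$ and $|m'(u)|\ll(1+u)^{-2}$. For $x\ge0$, \eqref{eq:tiltBE} and \eqref{eq:saddle} give
$$e^{\Psi^*(y)}\P(N\ge y)=\E_h\,e^{-h(N-y)}\one_{N\ge y}=m(h\sigma_h)+O(1/\sigma)=m(x)+O(1/\sigma).$$
This is \eqref{eq:cramer}. The lower tail is symmetric.

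Next, suppose that $\theta$ is at distance at least $\theta_0$ from $\pi\Z$. Proposition \ref{prop:bin} gives
$$|\E(e^{(h+\ii\theta)N}\mid\mathcal F)|\le e^{-cM}\E(e^{hN}\mid\mathcal F).$$
Since $|\Psi(z)|\ll|z|\log n$, the Cauchy--Schwarz inequality shows that $\P_h(M<c\log n)\le n^{-c/4}$ once $h_0$ is small. Hence $|\chi(\theta)|\ll n^{-c}$.

Let $g(z)=\E(-1)^Ne^{zN}/\E e^{zN}$, which is analytic and bounded on $|z|\le z_0$. For integer $y$ and $|\theta|\le\theta_0$ we have $\chi(\theta+\pi)=(-1)^yg(h+\ii\theta)\chi(\theta)$. Therefore
$$\P_h(N=y)=\frac1{2\pi}\int_{-\theta_0}^{\theta_0}\chi(\theta)\big(1+(-1)^yg(h+\ii\theta)\big)\,d\theta+O(n^{-c}).$$
By \eqref{eq:taylor}, the integrand is the sum of $e^{-\sigma_h^2\theta^2/2}(1+(-1)^yg(h))$, an odd function, and an error
$$O\big((\theta^2+\sigma^2\theta^4+\sigma^4\theta^6)e^{-\sigma_h^2\theta^2/4}\big).$$
The error integrates to $O(\sigma^{-3})$. Since $1+(-1)^yg(h)=2\P_h(N\equiv y\bmod 2)$ and $\P(N=y)=e^{-\Psi^*(y)}\P_h(N=y)$, we obtain \eqref{eq:local}.

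Finally, $g(h)=g(0)+O(|h|)$. By \eqref{eq:local} and \eqref{eq:saddle}, the term $k=\mu+x\sigma$ of \eqref{eq:TV} is $O(\sigma^{-2}(1+|x|^3)e^{-x^2/4})$ when $|x|\le c\sigma$. These terms sum to $O(1/\sigma)$. The others contribute $O(n^{-c})$, by \eqref{eq:cramer} and its analogue for the lower tail.
\end{proof}

Section \ref{sec:LY} derives Theorem \ref{thm:LY} and Proposition \ref{prop:bin} from Propositions \ref{prop:loc}--\ref{prop:switch}. Those three propositions are proved in Sections \ref{sec:loc}, \ref{sec:exp} and \ref{sec:switch}. The appendix contains some estimates for sums of the $\xi_i$.

\section{Proof of Theorem \ref{thm:LY} and Proposition \ref{prop:bin}}\label{sec:LY}

\subsection{Grouping the sites}
Fix a small $\ep>0$, and then a large $B=B(\ep)$. Divide the sites into consecutive \emph{groups} $1,\dots,S$, each with between $B$ and $2B$ sites. In this section $I$ and $J$ are intervals of groups, and $|I|$ counts groups.

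Define $U(I)$ from $N$ by the same formula as before, so that \eqref{eq:mobius} still holds. The new $U(I)$ is the sum of the old ones over the intervals of sites that begin in the first group of $I$ and end in the last. There are at most $4B^2$ of these, each of length at least $(|I|-2)B$. By Proposition \ref{prop:loc}, for $B$ large,
\begin{equation}\label{eq:rare}
\P(U(I)\ne0)\le\ep^{|I|}\qquad(|I|\ge3).
\end{equation}
By (B1), each regular coefficient is nonzero with probability $\gg1$. So we may also assume that, for every $j$, the coefficients of the last $j$ groups all vanish with probability at most $\ep^j$.

\begin{lemma}\label{lem:cover}
Let $\eta\le1/4$. For each $I\subset J$ with $|I|\ge3$, let $\mathcal E_I$ be an event of probability at most $\eta^{|I|}$. Assume that events attached to disjoint intervals are mutually independent. Let $\mathcal C$ be the union of the $I$ for which $\mathcal E_I$ occurs. Then $\P(|\mathcal C|\ge u)\le2^{|J|}\eta^{u/4}$.
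\end{lemma}

\begin{proof}
A minimal subcover of $\mathcal C$ splits into two families of disjoint intervals, and one of them has total length at least $|\mathcal C|/2$. Summing over all disjoint families $\mathcal I$, and listing intervals by their left endpoints, we get
$$\E\,\eta^{-|\mathcal C|/4}\le\sum_{\mathcal I}\prod_{I\in\mathcal I}\eta^{-|I|/2}\P(\mathcal E_I)\le\Big(1+\sum_{m\ge3}\eta^{m/2}\Big)^{|J|}\le2^{|J|}.$$
Now apply Markov's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LY}}
An interval $J$ of $m+1$ groups has $m$ gaps between consecutive groups. A set $\mathcal S$ of gaps cuts $J$ into pieces. Let $N^{\mathcal S}$ be the sum of $N$ over these pieces. By \eqref{eq:mobius}, it equals $N(J)$ minus the sum of the $U(I)$ over those $I\subset J$ that cross a gap in $\mathcal S$. Put
$$w(J)=\sum_{\mathcal S}(-1)^{|\mathcal S|}\,\E e^{zN^{\mathcal S}} .$$
If $J$ ends at the last group, define $\tilde w(J)$ in the same way, with the extra factor $(-1)^{\deg P_{J'}}$ inside the expectation. Here $J'$ is the last piece, and $\deg0:=0$.

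The pieces are independent. Hence, for a set $\mathcal R$ of gaps, the product of $w$ over the pieces of $\mathcal R$ is $\sum_{\mathcal S\supset\mathcal R}(-1)^{|\mathcal S\setminus\mathcal R|}\E e^{zN^{\mathcal S}}$. The sum of this over all $\mathcal R$ is $\E e^{zN(J)}$. The same holds with the extra factor.

Write $Z_b=\E e^{zN([1,b])}$ and $Z_0=1$. Sorting the sets $\mathcal R$ by their last piece gives
\begin{equation}\label{eq:renewal}
Z_b=\sum_{a=1}^bZ_{a-1}w([a,b]),\qquad \E(-1)^{N_n}e^{zN_n}=\sum_{a=1}^SZ_{a-1}\tilde w([a,S]).
\end{equation}
We claim that, for $|z|\le z_0$ with $z_0=z_0(B)$ small,
\begin{equation}\label{eq:weights}
|w(J)|,\ |\tilde w(J)|\le10^{-m}\qquad(m\ge1).
\end{equation}

Call a gap \emph{bad} if it is crossed by some $I\subset J$ with $|I|\ge3$ and $U(I)\ne0$. In the case of $\tilde w$, call it bad also if all coefficients to its right vanish. Let $\mathcal G$ be the set of bad gaps. By \eqref{eq:rare} and Lemma \ref{lem:cover}, each fixed set $G$ satisfies
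$$\P(\mathcal G=G)\le2^{m+1}\ep^{|G|/8}+\ep^{|G|/2}\le2^{m+2}\ep^{|G|/8}.$$

For a gap $g$, let $u_g$ be the value of $U$ on the two groups adjacent to $g$. Then
$$N^{\mathcal S}=N^{\mathcal S\cap\mathcal G}-\sum_{g\in\mathcal S\setminus\mathcal G}u_g,$$
and the extra factor in $\tilde w$ depends on $\mathcal S$ only through $\mathcal S\cap\mathcal G$. Summing first over $\mathcal S\setminus\mathcal G$, we see that both $|w(J)|$ and $|\tilde w(J)|$ are at most
\begin{equation}\label{eq:holder}
\sum_G\sum_{\mathcal S\subset G}\E\Big[\one_{\mathcal G=G}\;e^{|z|N^{\mathcal S}}\prod_{g\notin G}|1-e^{-zu_g}|\Big].
\end{equation}

By Proposition \ref{prop:exp} and Jensen's inequality, for small $z_0$ we have $\E e^{4|z|N^{\mathcal S}}\le2^{m+1}$. By the same proposition we may also arrange that $\E|1-e^{-zu_g}|^4\le\ep^{1/8}$. The $u_g$ with $g$ even are independent, and so are those with $g$ odd. Apply H\"older's inequality with four factors: the indicator, the exponential, the even gaps and the odd gaps. There are $3^m$ pairs $(G,\mathcal S)$, so \eqref{eq:holder} is at most
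$$3^m\big(2^{2m+3}\ep^{m/8}\big)^{1/4}.$$
This proves \eqref{eq:weights} when $\ep$ is small. For a single group, Proposition \ref{prop:exp} gives $|w-1|\le1/10$ and $|\tilde w|\le2$ when $z_0$ is small.

We now show by induction that $|Z_b/Z_{b-1}-1|\le1/2$. If this holds for all smaller indices, then $|Z_{b-1-m}/Z_{b-1}|\le2^m$. So \eqref{eq:renewal} gives
$$|Z_b/Z_{b-1}-1|\le\frac1{10}+\sum_{m\ge1}2^m10^{-m}<\frac12 .$$
Thus $Z_S\ne0$ and $|\Psi_n(z)|\le S\ll\log n$. The second identity in \eqref{eq:renewal} gives
$$|\E(-1)^{N_n}e^{zN_n}|\le\Big(4+\sum_{m\ge1}2^{m+1}10^{-m}\Big)|Z_S|\le5|Z_S|.$$
This completes the proof.\qed

\subsection{Proof of Proposition \ref{prop:bin}}
Take $\delta$ and $B_0$ from Proposition \ref{prop:switch}. Choose $\ep$ small in terms of $\delta$, and then $B\ge B_0+2$ large. Let $k_0$ correspond to $4B$. Inside the sites $[k_0,T-1]$, choose $m\ge T/(10B)$ disjoint triples of consecutive groups. Then $S\le30m$.

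In each triple, let $k$ be the first site of the middle group. Take independent copies of the blocks $k$ and $k+1$, and toss a fair coin to decide whether the originals or the copies are used. This does not change the law of $N_n$.

Let $\mathcal E_I$ be the event that $U(I)\ne0$ for some setting of the coins. By \eqref{eq:rare} and a union bound, $\P(\mathcal E_I)\le(2\ep)^{|I|}$ for $|I|\ge3$. Form $\mathcal C$ as in Lemma \ref{lem:cover}. Call a triple $J$ \emph{active} if $N'(J)-N(J)=2$ and its middle group is not in $\mathcal C$. Activity does not depend on the coins.

Turning the coin of an active triple $J$ affects only those $U(I)$ for which $I$ contains the middle group. The ones with $|I|\ge3$ vanish, and the others have $I\subset J$. So, by \eqref{eq:mobius}, passing to the copies increases $N_n$ by exactly $2$, whatever the other coins show.

Let $M$ be the number of active triples. Let $\mathcal F$ be generated by the coefficients, their copies and the coins of the inactive triples. This gives the required conditional law.

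The events $N'(J)-N(J)=2$ are independent, each of probability at least $\delta$. So at least $\delta m/2$ of them occur, except with probability $e^{-cm}$. Also
$$\P(|\mathcal C|\ge\delta m/4)\le2^{30m}(2\ep)^{\delta m/16}\le e^{-m}.$$
Hence $M\ge\delta m/4\gg\log n$, except with probability $n^{-c}$.\qed

\section{Proof of Proposition \ref{prop:loc}}\label{sec:loc}

\subsection{Preliminary estimates}
We use the following facts on regular variation \cite[Theorems 1.5.6 and 1.5.12]{BGT}. There is a nondecreasing function $D\ge K$ on $[1,\infty)$, regularly varying with index $1/p$, such that
\begin{equation}\label{eq:D}
mV(D(m))\asymp D(m)^2 .
\end{equation}
Also, Potter's bounds hold: if $F$ is regularly varying with index $\beta$ and locally bounded above and away from $0$, then for $u'\ge u$ the ratio $F(u')/F(u)$ lies between constant multiples of $(u'/u)^{\beta\mp\ep}$.

By (B1), $V\gg1$ on $[K,\infty)$, so $D(m)\gg m^{1/2}$. The next lemma is proved in the appendix.

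\begin{lemma}\label{lem:sums}
Let $G$ be an interval of $m$ regular indices, and let $b_i=O(1)$ be real.
\begin{itemize}
\item[(a)] We have $\E\max_{G'}|\sum_{i\in G'}b_i\xi_i|\ll D(m)$, where $G'$ runs over the subintervals of $G$. The same holds for the recentered variables if the law of each $\xi_i$ is multiplied by a density bounded by $2$.
\item[(b)] If $|b_i|\gg1$ for $\gg m$ indices $i$, then for $|\theta|\le cD(m)$,
$$\Big|\E\exp\Big(\frac{\ii\theta}{D(m)}\sum_{i\in G}b_i\xi_i\Big)\Big|\le\exp\big(-c\min(|\theta|,\theta^2)\big).$$
\item[(c)] If $|b_i|\asymp1$ on $G$, $w>0$ and $\ell=\lceil1/w\rceil$, then
$$\sup_{u\in\R}\P\Big(\Big|\sum_{i\in G}b_i\xi_ie^{-iw}-u\Big|\le cD(\ell)e^{-w\max G}\Big)\ll e^{-cm/\ell}.$$
\end{itemize}
\end{lemma}

The typical size of block $k$ is $s_k$, where for $0\le k\le T$ we put
$$s_k=2^{k\rho}D(2^k),\qquad s_{2T-k}=2^{T\rho+(k-T)\rho'}D(2^k).$$
Since $\rho,\rho'>-1/p$, there is $\gamma>0$ such that $s_k\ll2^{-\gamma|k-t|}s_t$ whenever $t$ lies between $k$ and $T$. For all $k,t$ we have $s_k\ll2^{C|k-t|}s_t$. Put
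$$A_k=s_k^{-1}\max_{\pm}\max_{G}\Big|\sum_{i\in G}(\pm1)^ic_i\xi_i\Big|,$$
where $G$ runs over the subintervals of $\B_k$. The $A_k$ are independent. By Lemma \ref{lem:sums}(a), together with the first moment bound for the non-regular indices, $\E A_k\ll1$.

Let $k'=\min(k,T)$. Summation by parts gives
\begin{align}
|X_k(\pm e^{-w})|&\le A_ks_k\exp(16\cdot2^{k'}|w|)&&(w\in\mathbb C),\label{eq:abel1}\\
|X_k(\pm e^{-w})|&\le A_ks_k(1+8\cdot2^{k'}|w|)\exp(-2^{k'}\Re w)&&(k\ge1,\ \Re w\ge0).\label{eq:abel2}
\end{align}
For $1\le t\le T$, an interval $\mathcal U\subset\W_t$ and a function $f$ of $w$, write
$$\|f\|_{\mathcal U}=s_t^{-1}\max_{0\le j\le2}\,2^{-jt}\sup_{\mathcal U}|f^{(j)}| .$$
Work within distance $2^{-t-2}$ of $\W_t$. Use \eqref{eq:abel1} if $k\le t$ or $t=T$, and \eqref{eq:abel2} otherwise. Cauchy's estimates then give, for every $k$,
\begin{equation}\label{eq:influence}
\|X_k(\pm e^{-w})\|_{\W_t}\ll A_k2^{-\gamma|k-t|}.
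\end{equation}

We will also use the following form of Jensen's inequality. If $f$ is analytic on $|z|\le R$ and has zeros $\zeta_1,\dots,\zeta_u$ inside this disc, then
\begin{equation}\label{eq:blaschke}
|f(z)|\le\max_{|\zeta|=R}|f(\zeta)|\,\prod_{j=1}^u\Big|\frac{R(z-\zeta_j)}{R^2-\bar\zeta_jz}\Big| .
\end{equation}
A factor with $|z|,|\zeta_j|\le\beta R$ is at most $2\beta/(1+\beta^2)$.

\subsection{Stability of the roots in one window}

\begin{lemma}\label{lem:stable}
Let $1\le t\le T$, and let $\mathcal U\subset\W_t$ be an interval. Let $f,g$ be random entire functions, real on $\R$. Suppose that, for one choice of sign, $f(w)-X_t(\pm e^{-w})$ is independent of block $t$. Suppose also that
$$\E\|f\|_{\mathcal U}\le H,\qquad\E\|g\|_{\mathcal U}\le\ep,\qquad H\ge1,\qquad\ep\ge2^{-t/2}.$$
Then $f$ and $f+g$ have the same number of zeros in $\mathcal U$, except with probability $O((H\ep)^{1/3})$.
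\end{lemma}

\begin{proof}
We may assume that $u=(H\ep)^{1/3}<1$ and that $t$ is large. Divide all functions by $s_t$, and use $2^tw$ as the variable.

Fix a point of $\overline{\mathcal U}$ and a unit vector $(e_1,e_2)$. The contribution of block $t$ to $e_1f+e_2f'$ is $\sum b_i(e_1-e_2i2^{-t})\xi_i/D(2^t)$, with $|b_i|\asymp1$. For a fixed proportion of $i\in\B_t$ we have $|e_1-e_2i2^{-t}|\gg1$. So Lemma \ref{lem:sums}(b) applies in every direction.

Esseen's inequality \cite{Es} states that a random vector $Z\in\R^d$ satisfies
$$\sup_a\P(|Z-a|\le\eta)\ll_d\eta^d\int_{|\theta|\le1/\eta}|\E e^{\ii\theta\cdot Z}|\,d\theta .$$
Since $D(2^t)\gg2^{t/2}$, we conclude that at each fixed point, for $\eta\ge2^{-t/2}$,
\begin{equation}\label{eq:smallball}
\P(|f|\le\eta)\ll\eta,\qquad\P(|f|\le\eta,\ |f'|\le\eta)\ll\eta^2 .
\end{equation}

Let $H'=H/u$ and $\eta=\ep/u$. Outside an event of probability $2u$, we have $\|f\|_{\mathcal U}\le H'$ and $\|g\|_{\mathcal U}\le\eta$. If the two counts differ, then some $f+\vartheta g$ with $0\le\vartheta\le1$ vanishes at an endpoint of $\mathcal U$ or has a multiple zero in $\overline{\mathcal U}$. In the first case $|f|\le\eta$ at an endpoint. In the second case $|f|,|f'|\le2\eta$ at a point of a fixed net of mesh $\eta/H'$. By \eqref{eq:smallball}, these cases have probability $O(\eta+H'\eta)=O(u)$.
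\end{proof}

\subsection{Reduction to adding one block}
We shall prove the following estimate. Let $t\in J$, let $k\notin J$ be adjacent to $J$, and put $r=|k-t|$. Then
\begin{equation}\label{eq:add}
\P\big(Y_t(J\cup\{k\})\ne Y_t(J)\big)\ll e^{-cr}.
\end{equation}

This implies Proposition \ref{prop:loc}. Indeed, for $b-a\ge2$, the contribution of window $t$ to $U([a,b])$ is
$$\big[Y_t([a,b])-Y_t([a,b-1])\big]-\big[Y_t([a+1,b])-Y_t([a+1,b-1])\big].$$
If $a\le t\le(a+b)/2$, then by \eqref{eq:add} both brackets vanish except with probability $O(e^{-c(b-a)})$. For the other $t$, pair the terms the other way. Then sum over $t$.

By reversal, it suffices to prove \eqref{eq:add} for $t\le T$, provided that we treat the root $0$ separately from the others. We may assume that $r$ is large. If $r\le100t$, then \eqref{eq:add} follows from \eqref{eq:influence} and Lemma \ref{lem:stable}, with $H=C$ and $\ep=C\max(2^{-\gamma r},2^{-t/2})$.

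\subsection{Windows far from the unit circle}\label{sec:low}
Now let $r>100t$, so that $k=t+r$. Block $t$ may be too short to give enough anti-concentration, so we use coefficients of intermediate degree. Put
$$M=2^{\lfloor r/4\rfloor},\qquad L=2^{t+1}\le2M^{1/20},\qquad\Omega=(0,e^{-1/L}].$$
The positive part of window $t$ lies in $\Omega$, and the negative part is handled by symmetry. We have $M\le2^{T/2}$. All indices in $[L,2M)$ occur in $P_J$, and all indices of $X_k$ are at least $2M$.

Outside an event of probability $O(1/M)$, the following two bounds hold:
\begin{equation}\label{eq:good}
|c_i\xi_i|\le M(1+i)^C\ \text{ for all }i,\qquad |c_j\xi_j|\ge1/M\ \text{ for some }j\in[M^{1/10},2M^{1/10}].
\end{equation}
Let $Q$ be the part of $P_J$ of degree less than $M$. For $0\le\vartheta\le1$ write
$$P_J+\vartheta X_k=x^M(q+H+R_\vartheta),\qquad q=x^{-M}Q,\qquad H=\sum_{0\le j<\sqrt M}c_{M+j}\xi_{M+j}x^j .$$
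Assume \eqref{eq:good}. For a constant $C_1$, we have $|Q|\le M^{C_1}$ on the closed unit disc. On $\Omega$ we have
$$|H|+|H'|+|R_\vartheta|+|R_\vartheta'|\le M^{C_1},\qquad|R_\vartheta(x)|\le M^{C_1}x^{\sqrt M}.$$
By Cauchy's formula there is $z_*$ with $|z_*|=1/2$ and $|Q(z_*)|\ge\beta:=\exp(-2M^{1/10})$.

Since $Q\not\equiv0$, the order of vanishing of $P_J+\vartheta X_k$ at $0$ does not depend on $\vartheta$. There are also no other roots in a neighbourhood of $0$ that is independent of $\vartheta$. So the count in the positive part of the window can change only if some $P_J+\vartheta X_k$ has a multiple root in $\Omega$, or vanishes at a positive endpoint of the window.

Every multiple root in $\Omega$ lies in
$$E=\{x\in\Omega:\ |q(x)|\le M^{C_1},\ |q'(x)|\le M^{C_1}\}.$$
This set depends only on $Q$. It is a union of $O(M)$ compact intervals, because its boundary points, other than $e^{-1/L}$, are roots of four nonzero polynomials of degree at most $M+1$. We claim that each component $[y-\Delta,y]$ satisfies
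\begin{equation}\label{eq:short}
\Delta\le y^{2\sqrt M}.
\end{equation}

Suppose not. Let $\nu=\lceil M^{1/4}\rceil$, and let $\tilde Q$ be the Lagrange interpolant of $Q$ at $\nu$ equally spaced points of the component. There $|Q|\le M^{C_1}y^M$. So on the unit disc,
$$|\tilde Q|\le M^{C_1}y^M\,\nu\,(2\nu/\Delta)^\nu\le\exp\big(CM^{1/4}\log M-M/(2L)\big)\le\beta/2 .$$
The polynomial $Q-\tilde Q$ has $\nu$ zeros in $\Omega$. Apply \eqref{eq:blaschke} with $R=1$ and $z=z_*$. Each factor is at most $1-c/L$, so
$$\beta/2\le2M^{C_1}(1-c/L)^\nu\le2M^{C_1}\exp(-cM^{1/5}).$$
This is false for large $M$, which proves \eqref{eq:short}.

Let $\mathcal Y$ consist of the right endpoints of the components of $E$ and the positive endpoints of the window. On each component, $|q'|$ and $|H'|$ are at most $M^{C_1}$. By \eqref{eq:short}, if the count changes, then
\begin{equation}\label{eq:hit}
|q(y)+H(y)|\le3M^{C_1}y^{\sqrt M}\qquad\text{for some }y\in\mathcal Y .
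\end{equation}

Condition on $Q$, which determines the $O(M)$ points of $\mathcal Y$. Apply Lemma \ref{lem:sums}(c) to the first $\lfloor\sqrt M/2\rfloor$ terms of $H(y)$. It has $\ell\le L$, and it gives anti-concentration at the scale $cM^\rho y^{\sqrt M/2}$. This exceeds the right side of \eqref{eq:hit}, because $y\le e^{-1/L}$. So \eqref{eq:hit} has probability $O(Me^{-c\sqrt M/L})=O(1/M)$. This proves \eqref{eq:add}.\qed

\section{Proof of Proposition \ref{prop:exp}}\label{sec:exp}

One large coefficient influences many windows. So it is not enough to bound the windows one at a time, and we arrange for Jensen's inequality to telescope.

Let $J=[a,b]$. By H\"older's inequality and the two symmetries, it suffices to count the nonnegative roots in the windows $t\le T$. We write $Y_t$ for these counts, and assume $a\le T$.

If $b>T$, merge the blocks $T,\dots,b$ into block $T$, and replace $A_T$ by $\sum_{T\le k\le b}A_ks_k/s_T$. This preserves independence, the bound $\E A_T\ll1$, and \eqref{eq:abel1}--\eqref{eq:abel2}. So we may assume $b\le T$. Note that $\deg P_J<8\cdot2^b$. Put
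$$F_\tau(w)=\sum_{k=a}^\tau X_k(e^{-w}),\qquad f=F_b,\qquad|F|_R=\max_{|w|\le R}|F(w)|,\qquad t_1=\max(a,1).$$
We split the roots into three classes. By H\"older's inequality, it is enough to prove the required bound for each class.

\subsection{The window at the origin}
Suppose that $a=0$ and $Y_0\ge u$, with $u$ large. Then $u<8\cdot2^b$. By \eqref{eq:blaschke}, for an absolute constant $c_1>0$,
$$|P_J(e^{-1})|\le e^{-3c_1u}\max_{|x|=e^{-1/4}}|P_J(x)| .$$
The maximum has bounded expectation. So $|P_J(e^{-1})|\le e^{-2c_1u}$, outside an event of probability $O(e^{-c_1u})$.

Apply Lemma \ref{lem:sums}(c) with $w=1$ and $G=[\kappa u,2\kappa u]$, where $\kappa=\min(c_1/2,1/8)$. It shows that the last inequality has probability $O(e^{-cu})$. Hence $\P(Y_0\ge u)\ll e^{-cu}$.

\subsection{Crowded windows}
Let $\Gamma=2e^{19}$. Call $t\in[t_1,b]$ \emph{crowded} if $Y_t\ge\Gamma2^{b-t}$. Let $Y^*$ be the sum of $Y_t$ over the crowded $t$.

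Suppose that $Y^*=u$, with $u$ large. Then $u<8\cdot2^b$. The corresponding $u$ zeros of $f$ all lie in $|w|\le w_0:=u2^{-b}/\Gamma$. By \eqref{eq:blaschke} with $R=u2^{-b}$, and by \eqref{eq:abel1},
$$|f(w_0)|\le(2/\Gamma)^ue^{16u}\sum_{k\le b}A_ks_k .$$
The last sum has expectation $O(s_b)$. So $|f(w_0)|\le s_be^{-2u}$, outside an event of probability $O(e^{-u})$.

Apply Lemma \ref{lem:sums}(c) with $w=w_0$ and $G=[2^b,2^{b+1})$. Here $\ell\asymp2^b/u$, and the scale of anti-concentration is
$$c\,2^{b\rho}D(\ell)e^{-w_0\max G}\gg s_bu^{-1}e^{-2u/\Gamma}.$$
This exceeds $s_be^{-2u}$. Hence $\P(Y^*=u)\ll e^{-cu}$.

\subsection{The remaining windows}
If window $b$ is not crowded, then $Y_b<\Gamma$. So consider $t_1\le t<b$. Put
$$\ell_k=\log(e+A_k),\qquad\tau(t)=\max\{k\in[t,b]:\ 2^{k-t}\le100\,\ell_k\}.$$
The function $\tau$ is nondecreasing. Summing geometric series gives
\begin{equation}\label{eq:tau}
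\sum_t2^{\tau(t)-t}\le200\sum_{k\in J}\ell_k .
\end{equation}

Let $r=r_t=2^{-t}$. Let $\Delta\subset\Delta'$ be the closed discs with center $3r/4$ and radii $r/4$ and $r/2$. Thus $\W_t\subset\Delta$. For $k>\tau(t)$ we have $A_k\le\exp(2^{k-t}/100)$. So \eqref{eq:abel2} gives
\begin{equation}\label{eq:tails}
\max_{\Delta'}|f-F_{\tau(t)}|\ll s_t,\qquad|f(r)-F_\tau(r)|\ll s_t\exp(-1.9\cdot2^{\tau-t})\quad(\tau(t)\le\tau\le b).
\end{equation}
Define
$$m_t(R)=\max(s_t,|F_{\tau(t)}|_R),\qquad\nu_t=\log\frac{m_t(4r)}{m_t(2r)},\qquad u_t=\log^+\frac{s_t}{|f(r)|}.$$

Apply the two-constants theorem in the domain $\{|w|<4r\}\setminus\Delta$. It gives an absolute $\omega\in(0,1)$ such that
$$|F|_{2r}\le\big(\max_\Delta|F|\big)^{\omega}|F|_{4r}^{1-\omega}$$
for every entire $F$. Hence
$$m_t(2r)\le e^{C\nu_t}\max\big(s_t,\max_\Delta|F_{\tau(t)}|\big).$$
With \eqref{eq:tails}, this gives $\max_{\Delta'}|f|\ll e^{C\nu_t}\max(s_t,\max_\Delta|f|)$. Since $r\in\Delta$, inequality \eqref{eq:blaschke} on $\Delta'$ yields
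\begin{equation}\label{eq:Yt}
Y_t\ll1+\nu_t+u_t .
\end{equation}

We first sum the $\nu_t$. We have $4r_{t+1}=2r_t$. For $k>t$, \eqref{eq:abel1} gives $|X_k(e^{-w})|\le s_t\exp(\ell_k+C2^{k-t})$ on $|w|\le2r_t$. Therefore
$$\log m_{t+1}(4r_{t+1})\le\log m_t(2r_t)+C2^{\tau(t+1)-t}+\sum_{\tau(t)<k\le\tau(t+1)}\ell_k .$$
In the same way,
$$\log m_{t_1}(4r_{t_1})\le\log s_{t_1}+C2^{\tau(t_1)-t_1}+\sum_{a\le k\le\tau(t_1)}\ell_k .$$
Also $m_t(2r_t)\ge s_t\gg s_{t_1}$. So the sum telescopes, and \eqref{eq:tau} gives
\begin{equation}\label{eq:nu}
\sum_t\nu_t\ll\sum_{k\in J}\ell_k .
\end{equation}

To handle $u_t$, define for $\tau\in[t_1,b]$
$$W_\tau=\max\big\{2^{\tau-t}:\ t_1\le t\le\tau,\ |F_\tau(2^{-t})|\le s_t\exp(-1.8\cdot2^{\tau-t})\big\},$$
with $\max\emptyset=0$. This depends only on the blocks up to $\tau$.

Condition on the blocks before $\tau$, and apply Lemma \ref{lem:sums}(c) with $w=2^{-t}$ and $G=[2^\tau,\frac32\cdot2^\tau)$. The scale of anti-concentration is at least $cs_t2^{(\tau-t)\rho}\exp(-1.5\cdot2^{\tau-t})$. So a given $t$ qualifies with conditional probability $O(\exp(-c2^{\tau-t}))$. Thus $W_\tau$ has a bounded conditional exponential moment. By successive conditioning,
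\begin{equation}\label{eq:W}
\E\exp\Big(c\sum_\tau W_\tau\Big)\le C^{|J|}.
\end{equation}

Now let $t$ be a window that is not crowded. If $u_t<2\cdot2^{\tau(t)-t}$, then \eqref{eq:Yt} gives $Y_t\ll\nu_t+2^{\tau(t)-t}$. Otherwise, let $\tau'$ be the largest integer in $[\tau(t),b]$ with $u_t\ge2\cdot2^{\tau'-t}$. Then
$$Y_t\ll\nu_t+2^{\tau'-t}.$$
This follows from \eqref{eq:Yt} if $\tau'<b$, and from the fact that $t$ is not crowded if $\tau'=b$. Moreover, \eqref{eq:tails} gives $|F_{\tau'}(r)|\ll s_t\exp(-1.9\cdot2^{\tau'-t})$. Hence $2^{\tau'-t}\le\max(C,W_{\tau'})$.

Among the windows with a given $\tau'$, the numbers $2^{\tau'-t}$ are distinct powers of two. So their sum is at most $2\max(C,W_{\tau'})$. With \eqref{eq:tau} and \eqref{eq:nu}, we obtain
$$\sum_{t\text{ not crowded}}Y_t\ll\sum_{k\in J}\ell_k+\sum_\tau W_\tau .$$
The $\ell_k$ are independent, and $\E e^{\ell_k}\ll1$. Together with \eqref{eq:W} and the Cauchy--Schwarz inequality, this completes the proof.\qed

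\section{Proof of Proposition \ref{prop:switch}}\label{sec:switch}

We tilt the blocks $k$ and $k+1$ so that they produce a large bump, and we tilt their copies to produce a second bump. The first bump has no roots and the second has two. The bumps nearly agree wherever they fail to dominate the other blocks.

Put $L=2^k$ and $\alpha=\rho+1/p>0$. Let $\Lambda$ be a large constant, to be chosen independently of $B$. We take $k_0$ large in terms of $B$ and $\Lambda$. Implied constants depend on neither.

\subsection{The change of measure}
Let $\Theta(x)=L^{-1}\sum_{L\le i<2L}x^i$, and put
$$\Pi_0(x)=\Theta(x)+\Theta(-x),\qquad\Pi_1(x)=\Pi_0(x)-\tfrac{16}3x^L(1-x^L)\Theta(x).$$
These polynomials involve only the indices $[L,4L)=\B_k\cup\B_{k+1}$, and their coefficients are $O(1/L)$.

For a small $\eta=\eta(\Lambda)$, let $\psi_i$ be the variable $\xi_i\one_{|\xi_i|\le\eta D(L)}$ minus its mean. By (B1) and (B2),
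$$\E\psi_i^2\le\E\xi_i\psi_i\asymp\eta^{2-p}V(D(L)).$$
For $j\in\{0,1\}$, multiply the law of each $\xi_i$ with $L\le i<4L$ by $1+\theta_i\psi_i$. Choose the numbers $\theta_i$ so that the new mean of $X_k+X_{k+1}$ is $\Lambda s_k\Pi_j$. By \eqref{eq:D}, $|\theta_i|\ll\Lambda\eta^{p-2}/D(L)$. Hence
$$|\theta_i\psi_i|\ll\Lambda\eta^{p-1},\qquad\sum_i\theta_i^2\,\E\psi_i^2\ll\Lambda^2\eta^{p-2}.$$
Since $p>1$, we can fix $\eta$ so that $|\theta_i\psi_i|\le1$. Then each $1+\theta_i\psi_i$ is a probability density bounded by $2$.

Let $\Q$ be the measure obtained by using the tilt $j=0$ for the original blocks and the tilt $j=1$ for their copies. Then $\E(d\Q/d\P)^2\le C_\Lambda$, where $C_\Lambda$ does not depend on $B$, $k$ or $n$. By the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{eq:goal}
\Q(N'(J)-N(J)=2)\ge1/2,
\end{equation}
for then we may take $\delta=1/(4C_\Lambda)$. From now on, probabilities and expectations refer to $\Q$.

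\subsection{The shape of the two polynomials}
Write $x=\pm e^{-y/L}$. The windows of $J$ correspond to a subinterval of $[2^{-B-1},2^B]$ in the variable $y$. Put
$$\beta(y)=\int_1^2e^{-vy}\,dv\asymp\frac{e^{-y}}{1+y},\qquad\chi(y)=1-\tfrac{16}3e^{-y}(1-e^{-y}).$$
As $L\to\infty$, we have $\Theta(e^{-y/L})\to\beta(y)$ and $\Theta(-e^{-y/L})\to0$, locally uniformly for complex $y$. The function $\chi$ has exactly two positive zeros, $\log\frac43$ and $\log4$. Both are simple, and $\chi\gg1$ outside $[1/10,2]$.

Fix one of the two half-axes. Let $f_0(y)$ and $f_1(y)$ be the values of $P_J/s_k$ with the original blocks and with the copies. Then
$$f_j=\Lambda\beta_j+e_j+g\qquad(j=0,1).$$
Here $\beta_0=\beta$, while $\beta_1=\beta\chi$ on the positive half-axis and $\beta_1=\beta$ on the negative one. The function $g$ comes from the blocks other than $k$ and $k+1$. The function $e_j$ consists of the centered part of the two tilted blocks and the error in the above convergence. By Lemma \ref{lem:sums}(a) and summation by parts, there is a random $A$ with $\E A\ll1$ such that
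$$|e_j(y)|+|e_j'(y)|+|e_j''(y)|\le Ae^{-y}.$$

On window $t\in J$ we have $y\asymp2^{k-t}$. By regular variation, $s_t/s_k\asymp y^{-\alpha}$ there. So for $\mathcal U\subset\W_t$, the norm $\|s_kf\|_{\mathcal U}$ is comparable to the supremum over $\mathcal U$ of
$$[f](y)=y^\alpha\max_{0\le m\le2}y^m|f^{(m)}(y)| .$$
By \eqref{eq:influence}, the supremum of $[g]$ over any one window has bounded expectation.

Fix $\kappa>0$ with $6\kappa\le1$ and $4\kappa\le(1-\kappa)/\alpha$. Put
$$y_-=\Lambda^{-(1-\kappa)/\alpha},\qquad y_+=(1-\kappa)\log\Lambda .$$
Choose $B_0=B_0(\Lambda)$ so that the windows of $J$ cover $[y_-,y_+]$.

\subsection{Counting the roots}
On $[y_-,y_+]$ we have $\Lambda\beta(y)y^\alpha\gg\Lambda^\kappa/\log\Lambda$. This interval meets $O(\log\Lambda)$ windows, so the supremum of $[g]$ over it has expectation $O(\log\Lambda)$. Hence, as $\Lambda\to\infty$, the ratio $(e_j+g)/(\Lambda\beta)$ tends to zero in probability, uniformly on $[y_-,y_+]$. So does its derivative, uniformly on $[1/10,2]$.

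For large $\Lambda$, the following therefore holds with probability at least $3/4$. On the positive half-axis, $f_1$ has exactly two zeros in $[y_-,y_+]$ and $f_0$ has none. On the negative half-axis, neither has a zero there.

It remains to consider $y\notin[y_-,y_+]$. For $y<y_-$ we have $[\Lambda\beta+e_0]\ll(1+A)\Lambda^\kappa$ and
$$[f_1-f_0]\ll(1+A)(\Lambda y+1)y^\alpha\le(1+A)(\Lambda^\kappa y_-+\Lambda^{\kappa-1})(y/y_-)^\alpha .$$
For $y>y_+$ we have $\Lambda e^{-y}\le\Lambda^\kappa$ and $y^{\alpha+3}e^{-y}\le\Lambda^{2\kappa-1}$. Hence $[\Lambda\beta+e_0]\ll(1+A)\Lambda^{2\kappa}$ and
$$[f_1-f_0]\ll y^{\alpha+2}(\Lambda e^{-2y}+Ae^{-y})\ll(1+A)\Lambda^{3\kappa-1}/y .$$

On each side of $[y_-,y_+]$, number the windows of $J$ outwards by $d=0,1,\dots$. Let $\mathcal U$ be the part of the $d$th window that lies outside $[y_-,y_+]$. The block attached to this window is neither $k$ nor $k+1$, so it has its original law. By the choice of $\kappa$, Lemma \ref{lem:stable} applies with
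$$H=C\Lambda^{2\kappa},\qquad\ep=C\Lambda^{-3\kappa}2^{-cd}.$$
Its condition $\ep\ge2^{-t/2}$ holds because $k_0$ is large.

Sum over $d$, the two sides and the two half-axes. We find that $f_0$ and $f_1$ have equally many zeros outside $[y_-,y_+]$, except with probability $O(\Lambda^{-\kappa/3})$. This is at most $1/4$ for large $\Lambda$, which proves \eqref{eq:goal}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:sums}(a)}
For regular $i$ and $\lambda\ge K$, condition (B1) and $p>1$ give
\begin{equation}\label{eq:tailmean}
\E|\xi_i|\one_{|\xi_i|>\lambda}\le K\sum_{j\ge0}\frac{V(2^{j+1}\lambda)}{2^j\lambda}\ll\frac{V(\lambda)}\lambda .
\end{equation}
Split each $\xi_i$ at the level $D=D(m)$, and center both parts. By Doob's inequality, the bounded parts contribute $O((mV(D))^{1/2})$. By \eqref{eq:tailmean}, the other parts contribute $O(mV(D)/D)$. Both quantities are $O(D)$, by \eqref{eq:D}. A density bounded by $2$ at most doubles the moments that we used.\qed

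\subsection{Proof of Lemma \ref{lem:sums}(b)}
Let $\xi_i'$ be an independent copy of $\xi_i$, and let $\lambda\ge C$. Then $\P(|\xi_i|\le\lambda)\ge1/2$. By (B1), (B2) and \eqref{eq:tailmean},
$$\E(\xi_i-\xi_i')^2\one_{|\xi_i|,|\xi_i'|\le\lambda}\ge K^{-1}V(\lambda)-C\big(V(\lambda)/\lambda\big)^2\gg V(\lambda).$$
We have $1-\cos u\ge u^2/4$ for $|u|\le2$. Taking $\lambda=1/|s|$ therefore gives
$$|\E e^{\ii s\xi_i}|\le\exp\big(-cs^2V(1/|s|)\big)\qquad(0<|s|\le c).$$
Apply this with $s=\theta b_i/D(m)$, for the indices with $|b_i|\asymp1$. By (B1), $V$ is nondecreasing on $[K,\infty)$ up to a constant factor. Its index is less than $1$, so Potter's bounds give
$$V(1/|s|)\gg V(D(m))\min(1,1/|\theta|).$$
Multiply over these indices and use \eqref{eq:D}.\qed

\subsection{Proof of Lemma \ref{lem:sums}(c)}
Let $\Gamma$ be a large integer constant. We may assume $m\ge\Gamma\ell$. Choose in $G$ a total of $r=\lfloor m/(\Gamma\ell)\rfloor$ runs of $\ell$ consecutive indices, whose first elements $i_1<\dots<i_r$ are $\Gamma\ell$ apart. Let $Z_j$ be the part of the sum that comes from run $j$, and let $Z_j'$ be an independent copy. Put $d_j=D(\ell)e^{-i_jw}$.

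On run $j$ we have $e^{-iw}\asymp e^{-i_jw}$. So part (b) gives $\E(1-\cos(c(Z_j-Z_j')/d_j))\gg1$, and part (a) gives $\E|Z_j|\ll d_j$. Hence, for a small constant $\kappa>0$, the event
$$\kappa d_j\le|Z_j-Z_j'|\le d_j/\kappa$$
has probability at least $\kappa$. Call $j$ \emph{useful} when this event occurs. Choose $\Gamma$ with $e^{-\Gamma}\le\kappa^2/4$. Then the differences $|Z_j-Z_j'|$ at successive useful $j$ decrease by a factor of at least $4$.

Use independent fair coins to choose between $Z_j$ and $Z_j'$. This preserves the law of the sum. Condition on everything except the coins of the useful $j$, and let $r'$ be their number. The $2^{r'}$ possible values of the sum are at least $\frac23\kappa d_r$ apart. So at most one of them lies within $\kappa d_r/4$ of $u$. The probability of landing there is therefore at most
$$\E2^{-r'}\le(1-\kappa/2)^r\ll e^{-cm/\ell}.$$
Since $d_r\ge D(\ell)e^{-w\max G}$, this proves (c).\qed

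\end{document}
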